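\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The Ruelle invariant and the rotation numbers of closed Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\rot}{\op{rot}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}[1]{{\mathcal #1}}

\begin{document}
\maketitle

\begin{abstract}
Consider a Reeb flow on a closed $3$-manifold whose contact structure has torsion first Chern class. Following Ruelle, one can assign to each invariant measure the average rate at which the linearized flow rotates. We show that the rate of the contact volume lies between the infimum and the supremum of the rates of the closed orbits, and that on a rational homology sphere the same holds for every invariant measure. There is no genericity assumption. In particular, dynamically convex contact forms have nonnegative Ruelle invariant. The main step is a lower bound on the energy of holomorphic curves of bounded topology in a cobordism between two mapping tori.
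\end{abstract}

\section{Introduction}

Throughout this paper, $\lambda$ is a smooth contact form on a closed connected $3$-manifold $Y$, with contact structure $\xi=\op{Ker}(\lambda)$ and Reeb flow $\phi^t$. By a {\em Reeb orbit} we mean a periodic orbit $\gamma$ of this flow, and we write $T(\gamma)$ for its period. We assume that $c_1(\xi)$ is torsion, and we fix a Hermitian structure and a flat unitary connection $\nabla^0$ on $\xi$. For example, $\nabla^0$ could come from a trivialization. If $v\in\xi_y$ is nonzero, let $\varrho_T(y,v)$ be the number of turns that $d\phi^t(v)$ makes relative to a parallel frame as $t$ goes from $0$ to $T$. Changing $v$ changes this real number by less than $1$. The {\em rotation rate} of an invariant probability measure $\nu$ is
\[
\rot(\nu)=\lim_{T\to\infty}\frac1T\int_Y\max_v\varrho_T(y,v)\,d\nu(y).
\]
This is a continuous affine function of $\nu$, see \cite{ruelle,cgip}.

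Two cases are familiar. If $\nu$ is carried by a Reeb orbit $\gamma$, then $\rot(\nu)=\rho(\gamma)/T(\gamma)$, where the {\em rotation number} $\rho(\gamma)$ is half of the mean Conley-Zehnder index. If $\nu$ is the normalized contact volume, then $\rot(\nu)=\op{Ru}(\lambda)/\op{vol}(\lambda)$, where $\op{vol}(\lambda)=\int_Y\lambda\wedge d\lambda$ and $\op{Ru}(\lambda)$ is the {\em Ruelle invariant}, see \cite{h_ruelle}.

Many hypotheses in Reeb dynamics, such as dynamical convexity, are bounds on the indices of the Reeb orbits. These orbits need not be dense, and there may be only two of them. It is therefore a basic question whether such bounds say anything about the other trajectories, and in particular about the Ruelle invariant. Define
\[
I(\lambda)=\Big[\inf_\gamma\frac{\rho(\gamma)}{T(\gamma)},\ \sup_\gamma\frac{\rho(\gamma)}{T(\gamma)}\Big],
\]
where $\gamma$ ranges over all Reeb orbits. Our answer is:

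\begin{theorem}
\label{thm:main}
Let $\lambda$ be any contact form on $Y$ with $c_1(\xi)$ torsion.
\begin{itemize}
\item[(a)] The ratio $\op{Ru}(\lambda)/\op{vol}(\lambda)$ belongs to $I(\lambda)$.
\item[(b)] If $Y$ is a rational homology sphere, or more generally if the Reeb orbits span $H_1(Y;\R)$, then the set of rotation rates of all invariant probability measures is equal to $I(\lambda)$.
\end{itemize}
\end{theorem}

A contact form on $S^3$ is {\em dynamically convex} \cite{hwz} if all of its Reeb orbits have Conley-Zehnder index at least $3$. Chaidez and Edtmair \cite{ce} prove a positive lower bound for the suitably normalized Ruelle invariant of a convex hypersurface in $\R^4$, and they show that no such bound holds for dynamically convex forms. The following bound is therefore optimal.

\begin{corollary}
\label{cor:dc}
If $\lambda$ is a dynamically convex contact form on $S^3$, then $\op{Ru}(\lambda)\ge0$. Moreover, $\liminf_{T\to\infty}T^{-1}\min_{y,v}\varrho_T(y,v)\ge0$.
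\end{corollary}

For geodesic flows, the rotation counts conjugate points.

\begin{corollary}
\label{cor:finsler}
On a closed oriented Finsler surface, the Liouville average of the asymptotic number of conjugate points per unit length lies between the infimum and the supremum of this quantity over the closed geodesics.
\end{corollary}

Some cases of Theorem~\ref{thm:main} follow from earlier work. Irie's equidistribution theorem \cite{irie} gives (a) for $C^\infty$-generic $\lambda$. This does not pass to the limit, because the long orbits of a perturbation need not be close to any orbit of $\lambda$; the ergodic closing lemma \cite{mane} has the same drawback. Ergodic measures with nonzero Lyapunov exponents are approximated by closed orbits by Katok's theorem \cite{katok}, and asymptotic linking for pseudo-rotations of the disk is computed in \cite{blp}. The theorem can be viewed as a counterpart, for the Ruelle invariant, of Hutchings' theorem \cite{h_calabi} comparing the Calabi invariant with the mean action of periodic orbits. When the Reeb orbits do not span $H_1(Y;\R)$, we prove only (a).

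We deduce Theorem~\ref{thm:main} from an energy bound for holomorphic curves of bounded topology, stated below as Theorem~\ref{thm:energy}. The main outside inputs are the recent theorem that every Reeb flow in dimension three has a Birkhoff section \cite{birkhoff}, and the existence of holomorphic curves in mapping tori \cite{cppz,edtmair}.

\section{Birkhoff sections}
\label{sec:birkhoff}

In this section we restate the problem in terms of a surface diffeomorphism.

\subsection{The return map}

A {\em Birkhoff section} is a compact immersed surface whose boundary consists of Reeb orbits, whose interior is embedded and transverse to the flow, and which meets every trajectory segment of some fixed length. By the main theorem of \cite{birkhoff}, every Reeb flow on a closed $3$-manifold has one.

Choose a link $\mc B$ of Reeb orbits which contains the boundary of a Birkhoff section, and whose components span the same subspace of $H_1(Y;\R)$ as the set of all Reeb orbits. Blow up each component of $\mc B$ to its torus of normal directions. The flow extends smoothly to the resulting compact manifold $Y_{\mc B}$. A closed $1$-form on $Y_{\mc B}$ dual to the Birkhoff section has integral at least $1$ on all sufficiently long trajectory segments in the interior, and hence also on those in the boundary. By Schwartzman's criterion \cite{schwartzman,fried}, $Y_{\mc B}$ fibers over the circle with connected fibers transverse to the flow.

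Let $S$ be a fiber and let $\varphi:S\to S$ be the return map. It is smooth up to the boundary and preserves $\omega_0=d\lambda|_S$. The form $\omega_0$ is positive on the interior $S^\circ$. It vanishes to exactly first order along $\partial S$, since the pullback of $\lambda\wedge d\lambda$ does so along $\partial Y_{\mc B}$. Near each boundary circle we can therefore choose coordinates $\theta\in\R/\Z$ and $p\ge0$ such that $(\theta,\sqrt p)$ is a smooth chart and $\omega_0=dp\wedge d\theta$. Projecting along the flow identifies $TS^\circ$ with $\xi$, so $\nabla^0$ is also a connection on $TS^\circ$.

\subsection{The rotation cocycle}
\label{sec:cocycle}

We will prove Theorem~\ref{thm:main} by showing that the following situation is impossible.
\begin{itemize}
\item[$(*)$] There is a real number $m$ with $\rho(\gamma)\ge m\int_\gamma\lambda$ for all Reeb orbits $\gamma$, and an invariant probability measure $\nu$ with $\rot(\nu)<m$. Either $\nu$ is the normalized contact volume (the {\em volume case}), or $\nu$ is ergodic and the Reeb orbits span $H_1(Y;\R)$ (the {\em ergodic case}).
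\end{itemize}
We assume $(*)$ from now on. In the ergodic case, $\nu$ is not carried by a Reeb orbit. So in both cases $\nu$ induces a non-atomic $\varphi$-invariant probability measure $\bar\nu$ on $S^\circ$.

For $x\in S$, let $T_n(x)$ be the integral of $\lambda$ along the trajectory from $x$ to its $n$th return. Then $(\varphi^n)^*\lambda-\lambda=dT_n$. Let $G_n(x)$ be the maximal rotation of a vector in $\xi$ along this trajectory, minus $mT_n(x)$. This is a continuous function on $S$. By $(*)$, there are constants $M\ge1$ and $\delta,C>0$ such that for all large $n$,
\begin{equation}
\label{eqn:Gn}
|G_n|\le Mn,\qquad \int_S G_n\,d\bar\nu\le-\delta n,\qquad G_n>-C\ \text{ on }\partial S.
\end{equation}

Below, $C$ denotes a constant, varying from line to line, which depends only on the data fixed so far. We will introduce further parameters $\eps$, $n$ and $d$, in this order. A constant $C_\eps$ may also depend on $\eps$. It is important that {\em neither $C$ nor $C_\eps$ depends on $n$ or $d$}.

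\begin{remark}
\label{rmk:sign}
From here on, we use $\lambda$ only as a primitive of the invariant form $\omega_0$, and we use $(*)$ only through \eqref{eqn:Gn} and the inequality $\rho(\gamma)-m\int_\gamma\lambda\ge0$. We may therefore keep the flow, reverse the orientations of $S$ and $\xi$, and replace $\lambda$ by $-\lambda$. This changes the sign of $\rho(\gamma)-m\int_\gamma\lambda$, and changes the sign of $G_n$ up to a bounded error. So our argument also rules out $(*)$ with both inequalities reversed.
\end{remark}

\subsection{Homology classes of orbits}
\label{sec:homology}

Let $\Sigma$ be the closed surface obtained by collapsing each boundary circle of $S$ to a point, and let $g$ be its genus. We give $\Sigma$ the smooth structure in which $(\theta,\sqrt p)$ are polar coordinates. In the mapping torus of the homeomorphism of $\Sigma$ induced by $\varphi^n$, the collapsed points sweep out circles, which we call {\em cores}. Let $z_i$ be the real homology class of the $i$th core, divided by its degree over the base circle.

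\begin{lemma}
\label{lem:homology}
Let $n$ be a sufficiently large prime. If a loop in the mapping torus of $\varphi^n:S\to S$ maps into the span of the Reeb orbits in $H_1(Y;\R)$, then after collapsing its class has the form $\sum x_iz_i$. For an orbit of $\varphi^n$ of period $q$, we can take $|x_i|\le Cq$.
\end{lemma}

\begin{proof}
The mapping torus of $\varphi^n$ is an $n$-fold cover of $Y_{\mc B}$. For a large prime $n$, the map $1+\varphi_*+\dots+\varphi_*^{n-1}$ is invertible on $H_1(S;\R)$. The covering then induces an isomorphism on real first homology, and a bijection on boundary tori. By the choice of $\mc B$, the image of our loop lies in the subspace of $H_1(Y_{\mc B};\R)$ spanned by the boundary tori. This gives the first claim. For an orbit of period $q$, the image has norm at most $Cnq$. A class of degree one on a boundary torus of $Y_{\mc B}$ corresponds to $z_i/n$, and the circles of $\partial S$ correspond to zero. This gives the second claim.
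\end{proof}

\section{Holomorphic curves in mapping tori}
\label{sec:curves}

Next we collect the facts about holomorphic curves that we need. Our conventions are those of \cite{edtmair}.

\subsection{Basic terminology}

Let $f$ be a diffeomorphism of $\Sigma$ preserving an area form $\omega$ of total area $A$. Let $X=[0,1]\times\Sigma/(1,x)\sim(0,f(x))$ be the mapping torus, with circle coordinate $\tau$ and vertical tangent bundle $V$. An $f$-invariant $2$-form on $\Sigma$ induces a closed $2$-form on $X$, which we denote by the same letter. A function $H:X\to\R$ determines a vector field $R_H$ which spans the kernel of $\omega+dH\wedge d\tau$ and satisfies $d\tau(R_H)=1$. Its closed orbits are the {\em orbits of $H$}, and the {\em degree} of an orbit is the integral of $d\tau$. We call $H$ {\em nondegenerate} if all of its orbits are nondegenerate.

Give $\R\times X$ the symplectic form $\Omega=ds\wedge d\tau+\omega$. After translating the graph of $H$ to $\{s=0\}$, we call an almost complex structure $J$ {\em $H$-admissible} if it is independent of $s$, sends $\partial_s$ to $R_H$, and preserves $V$ compatibly with $\omega$. A {\em curve} is a $J$-holomorphic map from a possibly disconnected punctured compact Riemann surface, nonconstant on each component and asymptotic to orbits at the punctures. Its positive ends and its negative ends have the same total degree, called the {\em degree} of the curve. In particular, each component that is not closed has Euler characteristic $\chi\le0$.

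Suppose that $H_-<H_+$, and that $J$ is $\Omega$-compatible, $H_+$-admissible above the graph of $H_+$, and $H_-$-admissible below the graph of $H_-$. The {\em energy} $E(u)$ of a curve is the integral of $\Omega$ between the graphs, plus the integrals of $\omega+dH_\pm\wedge d\tau$ on the two ends. All three integrands are nonnegative.

\subsection{The index and adjunction formulas}

Let $\nabla$ be a unitary connection on $V$ with Chern form $\kappa$. If $\gamma$ is an orbit, let $G(\gamma)$ be the rotation number of the linearized flow along $\gamma$ relative to $\nabla$-parallel frames. Extend $G$ additively to collections of orbits. The Conley-Zehnder index of an orbit differs by at most $1$ from twice its rotation number in the same trivialization. So the Fredholm index of a curve $u$ of degree $q$, with positive ends $\alpha_+$ and negative ends $\alpha_-$, satisfies
\begin{equation}
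\label{eqn:index}
\op{ind}(u)\le-\chi(u)+2\int_u\kappa+2G(\alpha_+)-2G(\alpha_-)+2q.
\end{equation}

Now fix nondegenerate $H_\pm$ and an upper bound on the degree. There are finitely many possible pairs $\alpha_\pm$, and we fix a relative homology class for each pair. If $u$ is a connected somewhere injective curve, let $Z_u\in H_2(X)$ be the difference between its class and the fixed one. The relative adjunction formula and the writhe bound \cite[\S4]{h_index} give
\begin{equation}
\label{eqn:adjunction}
-\chi(u)\le\big\langle2\op{PD}[\alpha_+]-c_1(V),Z_u\big\rangle+O(1).
\end{equation}
Here the error depends only on the orbits and the fixed classes, and not on $J$ or $u$.

\subsection{Curves through given points}

A class $\Gamma\in H_1(X;\Z)$ is {\em monotone} if $[\omega]$ is a real multiple of $c_1(V)+2\op{PD}(\Gamma)$. If $[\omega]\in H^2(X;\R)$ is rational, then there are monotone classes of arbitrarily large degree.

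\begin{proposition}
\label{prop:existence}
Suppose that there is a monotone class of degree $d>\max(2g-2,0)$. Let $H_-$ be nondegenerate and let $H_+=H_-+\Lambda$ for a constant $\Lambda>0$. Then for every $J$ as above and any $k$ points, there is a curve $u$ of degree $d$ through these points with
\[
E(u)\le d\Lambda+\frac{kA}{d-g+1}+A+1.
\]
\end{proposition}

\begin{proof}
Edtmair \cite[\S1.2]{edtmair} defines $c_{d,k}(H_+,H_-)$ as the supremum, over $J$ and the points, of the infimum of the energies of such curves. It is nondecreasing in $k$. By \cite{cppz}, the periodic Floer homology of our monotone class has a $U$-cyclic element. By \cite[\S1.5]{edtmair}, this implies that $c_d=\sup_j(c_{d,j(d-g+1)}-jA)$ is finite. The shift and vanishing properties in \cite[\S1.3]{edtmair} then give $c_d(H_-+\Lambda,H_-)=d\Lambda$.
\end{proof}

In the other direction we use Hutchings' elementary capacities \cite{h_alt}. The $k$th capacity of the polydisk $P(a,b)$ is
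\[
\min\{ai+bj\mid i,j\in\Z_{\ge0},\ (i+1)(j+1)\ge k+1\}\ \ge\ 2\sqrt{ab(k+1)}-a-b.
\]
The definition of these capacities, and their monotonicity, conformality and disjoint union properties, give the following.

\begin{proposition}
\label{prop:polydisk}
Let $k_l\ge0$ be finitely many integers. In the interior of $\bigsqcup_lP(A_l,b_l)$ there is a disjoint union $Z$ of star-shaped domains with nondegenerate boundaries, with an almost complex structure $J_Z$ on its completion and $\sum k_l$ points in $Z$, such that every finite energy $J_Z$-holomorphic curve through these points has total action at least
\[
\sum_l\Big(2\sqrt{A_lb_l(k_l+1)}-A_l-b_l\Big)-\tfrac12.
\]
\end{proposition}

\section{A closed model for the return map}
\label{sec:model}

To apply \S\ref{sec:curves}, we replace $\varphi^n$ by a smooth diffeomorphism of $\Sigma$ preserving an area form that is close to $\bar\nu$ as a measure. The following proposition contains everything from this section that is used later.

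\begin{proposition}
\label{prop:model}
Assume $(*)$. Let $\eps>0$ be small and let $n$ be a large prime. Then there is an integer $\ell$ such that, for arbitrarily large $d$ and with $\eta=1/(\eps d)$, the following exist: a diffeomorphism $f$ of $\Sigma$ with mapping torus $X$, an invariant area form
\[
\omega=c\,\omega_0+\omega_*+\sum_{i\ge1} a_i\omega_i
\]
with one form $\omega_i$ for each core, a unitary connection $\nabla$ on $V$, and functions $H_t=K+t\eta F$ on $X$ for $0\le t\le1$, with $F>0$. They have the following properties.
\begin{itemize}
\item[(P1)] The class $[\omega]$ is rational, there is a monotone class of degree $d$, and $1\le A\le1+C\eps$.
\item[(P2)] The forms $\omega_0,\omega_*,\omega_i$ are invariant and nonnegative, and $c,a_i\ge\eps$. For $i\ge1$, the form $\omega_i$ is supported in a solid torus $N_i\subset X$. On each $N_i$, and near the support of $\omega_*$, the functions $H_t$ locally depend only on $\tau$.
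\item[(P3)] We have $c_1(V)=\sum_{i\ge1} w_i[\omega_i]$ with $|w_i|\le C$. Each orbit of $H_0$ of degree $q\le d$ is Poincar\'e dual to a class $\sum_{i\ge1} x_i[\omega_i]$ with $|x_i|\le Cq$.
\item[(P4)] The Chern form $\kappa$ is a linear combination of $\omega_0$ and the $\omega_i$ with coefficients bounded by $C$. Each orbit $\gamma$ of $H_t$ of degree $q\le d$ satisfies
\[
G(\gamma)\le n\Big(\int_\gamma F\,d\tau-Mq\Big)+Cq.
\]
If $t=0$, then also $G(\gamma)\ge-Cq$.
\item[(P5)] The function $H_t$ is nondegenerate for $t=0$, for $t=1$, and for almost every $t$.
\item[(P6)] There is a constant $\Lambda\le\eta(3M+C\eps)$ with $H_1+\eps\eta<H_0+\Lambda$. The region between the graphs of these two functions contains at most $\ell$ disjoint open polydisks $P(A_l,b_l)$, which avoid each $\R\times N_i$, such that $\sum A_l\le A$, $b_l\le3M\eta$, and
\[
v:=\sum_lA_lb_l\ge\eta(2M+\delta-C\eps).
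\]
\end{itemize}
\end{proposition}

\subsection{Two local modifications}

Suppose that $f$ is joined to $\varphi^n$ by an isotopy of $S^\circ$ through maps that preserve $\lambda$ up to exact forms, and that the isotopy is supported in a collar of $\partial S$ together with a disk. We can then continue the function $T_n$ along the isotopy, keeping it fixed off the support, to get a primitive $T_f$ of $f^*\lambda-\lambda$. We can also continue the rotation of each tangent vector relative to $\nabla^0$. This defines a function $G_f$ on $S^\circ$ in the same way as $G_n$.

\begin{lemma}
\label{lem:collar}
In any collar of $\partial S$, we can modify $\varphi^n$ in this way to a map $f$ which has the form $(\theta,p)\mapsto(\theta+\alpha,p)$ near each boundary circle, and which satisfies $|G_f-G_n|\le C$. We can arrange that the total rotation around each cycle of boundary circles is irrational.
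\end{lemma}

\begin{proof}
Near a boundary circle write $\varphi^n(\theta,p)=(\theta',p')$. Since $\varphi^n$ is a diffeomorphism of $S$, we can use $(\theta,\sqrt{p'})$ as coordinates. Then $p\,d\theta+\theta'dp'=dW$, where
\[
W=p'\big(\theta+h(\theta,\sqrt{p'})\big)
\]
and $h$ is smooth. The map $\theta\mapsto\theta+h(\theta,0)$ is a circle diffeomorphism, so $1+\partial_\theta h(\theta,0)>0$ and $h(\cdot,0)$ has oscillation less than $1$. Choose any $\alpha$ with $|\alpha-h(0,0)|<1$; a generic choice gives the irrationality. Replace $h$ by $\zeta h+(1-\zeta)\alpha$, where the cutoff $\zeta(p')$ vanishes near $0$, equals $1$ outside a thin collar, and has $|p'\zeta'|$ small. Up to errors that tend to zero with these two choices, the new function $W$ satisfies
\[
\partial_\theta\partial_{p'}W=1+\zeta\,\partial_\theta h(\theta,0)>0,\qquad
\partial_{p'}W=\theta+\zeta h(\theta,0)+(1-\zeta)\alpha.
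\]
So it generates an area-preserving diffeomorphism $f$. Linear interpolation of the generating functions gives the isotopy.

During the isotopy $\theta'$ changes by at most $3$, and $\partial p'/\partial p$ stays positive. So the image of $\partial_p$ stays within a half turn of $\partial_{p'}$. The direction of $\partial_{p'}$ in $\xi$ extends continuously to $\partial S$, and hence the rotation changes by at most $C$. Finally, near each boundary circle $\lambda=p\,d\theta+a\,d\theta+d\sigma$, where $a$ is a constant and $\sigma$ is a smooth function on the closed collar. Thus
\[
T_f=(p'\theta'-W)+a(\theta'-\theta)+\sigma\circ f-\sigma+\text{const},
\]
with the same constant as for $T_n$. So $|T_f-T_n|\le C$.
\end{proof}

The second modification makes a function $r$ constant near a regular point $x$. In a chart centered at $x$, let $\pi(z)=h(|z|)z/|z|$. Here $h$ vanishes near $0$, equals the identity outside a small interval, and satisfies $0\le h'\le2$, with $h'>0$ where $h>0$. The derivative of $\pi$ is symmetric and positive semidefinite, with norm at most $2$. So if the support of the modification is small enough, then
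\begin{equation}
\label{eqn:flatten}
|d(r\circ\pi)|\le3|dr|,\quad\text{and $d(r\circ\pi)$ never points opposite to $dr$.}
\end{equation}
We call the replacement of $r$ by $r\circ\pi$, at finitely many regular points with disjoint supports, a {\em flattening}.

\begin{lemma}
\label{lem:flatten}
Let $r$ be a smooth function on $S$ that is constant near $\partial S$, and let $c>0$. There is $\eta_0>0$ with the following property. If $r'$ is obtained from $r$ by at most two successive flattenings, then the Hamiltonian flow of $r'$ with respect to $c\,\omega_0$, for time at most $\eta_0$, rotates every tangent vector by at most $5$ turns relative to the connection $\nabla^0-2\pi im\lambda$.
\end{lemma}

\begin{proof}
Let $X_r$ and $X_{r'}$ be the Hamiltonian vector fields. Consider a nonconstant trajectory of $X_{r'}$. The linearized flow preserves $X_{r'}$, and by \eqref{eqn:flatten} the angle from $X_r$ to $X_{r'}$ changes by less than two turns. The trajectory has speed at most $9|X_r|$, so the direction of $X_r$ turns at a rate of at most $9$ times the norm of the covariant derivative of $X_r$. This proves the bound wherever $X_{r'}\ne0$, and by continuity on the closure of this set. Elsewhere the flow is locally the identity.
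\end{proof}

\subsection{Construction of the model}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
There are five steps.

{\em Step 1. A function dominating the rotation.} By \eqref{eqn:Gn}, we can choose a collar $U$ of $\partial S$ on which $G_n>-C$, and a smooth function $r:S\to[0,3M]$, such that
\begin{equation}
\label{eqn:r}
r=3M\ \text{ near }\overline U,\qquad r\ge M+\frac{G_n}{n},\qquad\int r\,d\bar\nu\le M-\delta+\eps.
\end{equation}
Call a point {\em good} for $r$ if it is a regular point or $r$ is constant near it. We can assume that $\bar\nu$-almost every point is good. Indeed, by Sard's theorem the critical values are covered by finitely many open intervals of small total length whose endpoints have $\bar\nu$-null preimages. We compose $r$ with a function close to the identity which is constant on these intervals and has positive derivative off their closures.

Triangulate $S\setminus U$ so that $r$ has oscillation at most $\eps$ on each triangle. Let $\ell$ be the number of triangles.

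In the ergodic case, use the ergodic theorem and Poincar\'e recurrence to choose a recurrent nonperiodic point $y$ of $\varphi^n$ with the following properties. All of the points $y_j=\varphi^{nj}(y)$ are good. The averages of $r$ over $y_0,\dots,y_{j-1}$ converge to a number at most $M-\delta+\eps$. The homology classes of the corresponding trajectories in the mapping torus, closed up by paths of bounded length and divided by $j$, converge to a class $z_*$. By Lemma~\ref{lem:homology}, these classes and $z_*$ lie in the span of the $z_i$. In the volume case put $z_*=0$.

{\em Step 2. The cohomology class and the degree.} Put $c=\eps$ in the ergodic case, and $c=1/\int_S\omega_0$ in the volume case. The form $\omega_i$ will have mass one on $\Sigma$ and will be Poincar\'e dual to $z_i$. The form $\omega_0$ will be exact away from the cores. Its Poincar\'e dual is therefore a combination $z_0$ of the $z_i$, whose coefficients are integrals of $\lambda$ over circles of $\partial S$. The span of the $z_i$ is a rational subspace, so we can choose $a_i^0\in(\eps,2\eps)$ such that
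\begin{equation}
\label{eqn:class}
c\,z_0+z_*+\sum_{i\ge1} a_i^0z_i
\end{equation}
is rational. This will be the Poincar\'e dual of $[\omega]$. Let $d$ be the degree of a monotone class for it, large enough that $\eta=1/(\eps d)$ is less than the number $\eta_0$ in Lemma~\ref{lem:flatten}.

{\em Step 3. The map and the area form.} In the volume case, put $r'=r$ and $\omega_*=0$. In the ergodic case, we close up the orbit of $y$ in a way that no orbit of degree at most $d$ can see.

First flatten $r$ at those of $y_0,\dots,y_d$ that are regular points. Choose the radii so that every $y_j$ remains good. Next choose a disk $D$ around $y$ such that $D,\varphi^n(D),\dots,\varphi^{nd}(D)$ are disjoint and the flattened function is constant near each of their closures. Choose a large $j$ with $y_j\in D$. Compose $\varphi^n$ with an area-preserving diffeomorphism that is compactly supported in $D\setminus\{y_1,\dots,y_{j-1}\}$ and sends $y_j$ to $y$. Its germ at $y_j$ can be prescribed, so we can arrange that the $j$th iterate of the new map is an irrational rotation near $y$. Flatten again to get a function $r'$ that is constant near each of $y_0,\dots,y_{j-1}$, with $|r'-r|\le\eps$. Choose a cycle of $j$ small disks around these points, invariant under the new map, on which $r'$ is constant. Let $\omega_*$ be an invariant nonnegative form with mass $1/j$ in the interior of each disk.

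In both cases, now apply Lemma~\ref{lem:collar} in a collar $U'\subset U$ that avoids all of the above disks. Choose $U'$ so thin that any orbit segment of length at most $d$ which meets $U'$ stays in $U$. The resulting map $f$ is a smooth diffeomorphism of $\Sigma$. Let $N_i$ be a thin invariant solid torus around the $i$th core on which $f$ is a rigid rotation, and let $\omega_i$ be an invariant nonnegative form of mass one supported in its interior.

In the ergodic case, the Poincar\'e dual of $[\omega_*]$ lies in the span of the $z_i$ and converges to $z_*$ as $j\to\infty$. So if $j$ is large, we can choose $a_i\in(\eps,2\eps)$ such that $[\omega]$ is exactly dual to \eqref{eqn:class}. In the volume case take $a_i=a_i^0$. This gives (P1). If $j$ is large and the disks are small, we also have
\begin{equation}
\label{eqn:mean}
\int_\Sigma r\,\omega\le M-\delta+C\eps.
\end{equation}

Choose a function $\beta(\tau)$ supported in $(0,1)$, with $0\le\beta\le1+\eps$ and integral $1$, and put $F=\beta r'+\eps$. The return map of $R_{t\eta F}$ is $f\circ\psi_t$, where $\psi_t$ is the time $t\eta$ Hamiltonian flow of $r'$. This flow is the same for $\omega$ as for $c\,\omega_0$. It is the identity on $U$ and on $D,\dots,\varphi^{nd}(D)$. Therefore no orbit of $f\circ\psi_t$ of period at most $d$ meets $D$.

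{\em Step 4. The connection.} The isotopy from $\varphi^n$ to $f$ identifies the complement of the cores in $X$ with the $n$-fold cover of $Y\setminus\mc B$. This gives a flat connection $\nabla^0$ on $V$ over this complement. It also gives a primitive $\lambda_f$ of $\omega_0$ there, which restricts to $\lambda$ on the fiber $\tau=0$ and has integral $T_f$ along orbit segments of degree one. Put $\nabla=\nabla^0-2\pi im\lambda_f$ outside the $N_i$. Its Chern form is $m\omega_0$.

The group $H^2(N_i,\partial N_i;\R)$ is generated by $[\omega_i]$. So we can extend $\nabla$ over $N_i$ with Chern form $m\omega_0+k_i\omega_i$. The constant $k_i$ can be computed on the fiber $\tau=0$, from the rotation of $\partial_p$ around the circles of $\partial S$ relative to $\nabla^0-2\pi im\lambda$. Hence $|k_i|\le C$. This proves the claims about $\kappa$ in (P4) and about $c_1(V)$ in (P3).

Let $\gamma$ be an orbit of $t\eta F$ of degree $q\le d$ which is not a cover of a core. Then $\gamma$ avoids the $N_i$. Let $x_1,\dots,x_q$ be the points along $\gamma$ at which $f$ is applied. The form $\kappa$ on $[0,1]\times\Sigma$ is pulled back from $\Sigma$. So we can compute $G(\gamma)$, up to an error of at most $Cq$, by adding the rotations due to $\psi_t$ and to $f$ at each step. Lemmas~\ref{lem:collar} and \ref{lem:flatten} give
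\begin{equation}
\label{eqn:steps}
\Big|G(\gamma)-\sum_{k=1}^qG_n(x_k)\Big|\le Cq.
\end{equation}
Since $\psi_t$ preserves $r'$, we have $\int_\gamma F\,d\tau=\sum(r'(x_k)+\eps)\ge\sum r(x_k)$. The upper bound in (P4) now follows from \eqref{eqn:r}. Suppose that $t=0$. If $\gamma$ avoids $U'$, then it is a Reeb orbit, and $G(\gamma)=\rho(\gamma)-m\int_\gamma\lambda\ge0$. Otherwise $\gamma$ stays in $U$, and \eqref{eqn:steps} gives $G(\gamma)\ge-Cq$.

To treat a core, apply Stokes' theorem to the strip swept out by a radius of $N_i$ under the flow. The form $\kappa$ vanishes on this strip. So the value of $G$ on the core, divided by its degree, is the mean rotation of the trajectories on $\partial N_i$. These lie in $U$, so the same two bounds hold. The claim about orbits in (P3) follows from Lemma~\ref{lem:homology} for Reeb orbits, and an orbit which stays in $U$ has class $qz_i$ for some $i$.

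{\em Step 5. Genericity and the polydisks.} So far we have taken $K=0$. Now let $K$ be a generic $C^\infty$-small function with $|K|\le\eps\eta$, vanishing on the $N_i$ and on the solid torus swept out by the disks carrying $\omega_*$. Then (P2) holds. The only simple orbits in these solid tori are their central circles, and all of their covers are nondegenerate. Elsewhere, the usual Sard-Smale argument for a one-parameter family applies, and gives (P5). If $K$ is small enough, then by compactness each orbit of $H_t$ of degree at most $d$ is close to an orbit of $t'\eta F$ of the same degree, with $t'$ close to $t$, and with $t'=0$ if $t=0$. So (P3) and (P4) persist after increasing $C$ by $1$.

Let $A_l$ be the $\omega$-area of the $l$th triangle from Step 1, and let $r_l$ be the minimum of $r$ on it. There is a constant $C_1\le C$ such that $H_1+\eps\eta<\eta(r_l+C_1\eps)$ over this triangle, and $H_1+\eps\eta<\eta(3M+C_1\eps)$ everywhere. Put $\Lambda=\eta(3M+(C_1+1)\eps)$. If $r_l<3M$, then the product of the open triangle with the rectangle
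\[
\eta(r_l+C_1\eps)<s<\eta(3M+C_1\eps),\qquad0<\tau<1,
\]
is a polydisk with $b_l=\eta(3M-r_l)$. Since $r=3M$ on $U$, we get $v\ge\eta\int_\Sigma(3M-r)\,\omega$. Together with \eqref{eqn:mean}, this gives (P6).
\end{proof}

\section{Proofs of the theorems}

\subsection{The energy of curves of bounded topology}

Take the data from Proposition~\ref{prop:model}, and suppose that $H_t$ is nondegenerate. Let $\mc J(t)$ be the set of pairs $(\mu,J)$ of the following kind. The function $\mu:\R\to[0,t]$ is nondecreasing, and is equal to $0$ for $s\ll0$ and to $t$ for $s\gg0$. The almost complex structure $J$ on $\R\times X$ sends $\partial_s$ to $R_{H_{\mu(s)}}$, preserves $V$ compatibly with $\omega$, and is independent of $s$ on each end. We usually omit $\mu$ from the notation. The closed form
\[
\Omega_\mu=\omega+d(H_{\mu(s)}d\tau)
\]
is nonnegative on $J$-complex lines. We define the energy of a curve $u$ from $\alpha_+$ to $\alpha_-$ by
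\begin{equation}
\label{eqn:energy}
E(u)=\int_u\Omega_\mu=\int_u\omega+\int_{\alpha_+}H_t\,d\tau-\int_{\alpha_-}H_0\,d\tau.
\end{equation}
Given $B>0$, call a curve {\em $B$-bounded} if it has degree $d$, has no closed components, and satisfies $-\chi\le Bd$.

\begin{theorem}
\label{thm:energy}
If $n$ is sufficiently large in terms of $\eps$ and $B$, then there is $J_1\in\mc J(1)$ such that every $B$-bounded $J_1$-holomorphic curve has energy at least $\eta d(M-\eps)$.
\end{theorem}

\begin{proof}
We use a max-min quantity in the style of McDuff-Siegel \cite{ms}, Hutchings \cite{h_alt} and Edtmair \cite{edtmair}, and we differentiate it in $t$, as in the equidistribution arguments of Marques-Neves-Song \cite{mns} and Irie \cite{irie}. For nondegenerate $H_t$, define
\[
e(t)=\sup_{J\in\mc J(t)}\min\Big(\eta dM,\ \inf_uE(u)\Big)\ge0,
\]
where $u$ ranges over the $B$-bounded $J$-holomorphic curves. Since $[\omega]$ is rational, the possible values of \eqref{eqn:energy} form a closed discrete set. So the supremum is attained. It suffices to show that $e(1)\ge\eta d(M-\eps)$.

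{\em Step 1. Monotonicity and transversality.} Let $t<t'$ and $J\in\mc J(t)$. Attach to the top of $J$ a long neck, followed by a fixed interpolation from $t$ to $t'$. This gives elements of $\mc J(t')$. Suppose that they admit $B$-bounded curves of bounded energy as the length of the neck goes to infinity. By SFT compactness \cite{behwz}, a subsequence converges to a building. The level corresponding to $J$, with its closed components removed, is $B$-bounded, and its energy is at most the limit of the energies. This shows that $e(t)\le e(t')$.

The same compactness and discreteness show that if $J$ attains the supremum, then so does any sufficiently small perturbation of $J|_V$ supported in a fixed region $\{|s|\le s_0\}$. Take $s_0$ large and the perturbation generic. Then every connected somewhere injective curve of positive degree is either regular or invariant under translation in $s$. This is the standard transversality statement for multisections, compare \cite[\S9]{h_pfh}: the projection to $\R\times S^1$ is a branched cover, whose deformations are unobstructed, and variations of $J|_V$ make the vertical part of the linearized operator surjective unless the curve is everywhere tangent to the span of $\partial_s$ and $J\partial_s$.

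{\em Step 2. The positive ends.} Let $J$ be generic in this sense, and let $u$ be a $B$-bounded curve with $E(u)\le\eta dM=M/\eps$. We claim that its positive ends satisfy
\begin{equation}
\label{eqn:top}
\int_{\alpha_+}F\,d\tau\ge d(M-\eps).
\end{equation}
Let $u'$ be a component of $u$, with degree $q$ and positive ends $\alpha_+'$. Then
\begin{equation}
\label{eqn:component}
n\Big(Mq-\int_{\alpha_+'}F\,d\tau\Big)\le Cq-\frac{\chi(u')}2+\Big|\int_{u'}\kappa\Big|.
\end{equation}
Indeed, if $u'$ is somewhere injective and regular, this follows from $\op{ind}(u')\ge0$, the bound \eqref{eqn:index}, and the two inequalities in (P4). If $u'$ is somewhere injective and translation invariant, then its positive end is also an orbit of $H_0$, and we apply both inequalities in (P4) to this orbit. The inequality passes to multiple covers by the Riemann-Hurwitz formula.

By (P2), each of the forms $a_i\omega_i$, $\omega_*$ and $c\,\omega_0+d(H_{\mu(s)}d\tau)$ is nonnegative on $J$-complex lines, and their sum is $\Omega_\mu$. Moreover $|\int_{u'}d(H_{\mu(s)}d\tau)|\le C\eta q$, and $c,a_i\ge\eps$. The description of $\kappa$ in (P4) therefore gives $\sum_{u'}|\int_{u'}\kappa|\le C_\eps$. Summing \eqref{eqn:component} over the components, we get
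\[
Md-\int_{\alpha_+}F\,d\tau\le\frac{(C+B)d+C_\eps}{n}.
\]
This implies \eqref{eqn:top} once $n\ge(C+B+C_\eps)/\eps$.

{\em Step 3. Differentiation.} We may assume that $e(1)<\eta dM$. Then for each nondegenerate $H_t$, Steps 1 and 2 show that $e(t)$ is the energy of a curve satisfying \eqref{eqn:top}.

The orbits of degree at most $d$ are nondegenerate for an open set of parameters $t$, which has full measure by (P5). On each component of this set they vary smoothly with $t$. The possible values of \eqref{eqn:energy} there are given by countably many smooth functions of $t$, one for each choice of ends and relative homology class. Since orbits are critical points of the action, the derivative of such a function is $\eta\int_{\alpha_+}F\,d\tau$.

Extend $e$ to a nondecreasing function on $[0,1]$. It is differentiable almost everywhere. The points at which $e$ agrees with a given smooth function but has a different derivative are isolated from one another, so there are only countably many of them. It follows from \eqref{eqn:top} that $e'(t)\ge\eta d(M-\eps)$ for almost every $t$. Hence
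\[
e(1)\ge e(0)+\int_0^1e'(t)\,dt\ge\eta d(M-\eps).\qedhere
\]
\end{proof}

\subsection{A stack of cobordisms}
\label{sec:stack}

We will apply Theorem~\ref{thm:energy} to pieces of a curve given by Proposition~\ref{prop:existence}. That proposition says nothing about topology. To control it, we stack many copies of one cobordism and average over them. Averaging of this kind is used to find curves of bounded topology in \cite{chp} and \cite{cp}.

Let $J_1\in\mc J(1)$, with associated function $\mu$. Apply Proposition~\ref{prop:polydisk} to the polydisks in (P6), with $k_l=\lfloor d^2A_lb_l\rfloor$. Since $\ell$ does not depend on $d$, for large $d$ this gives $Z$, $J_Z$ and $k\le d^2v$ points, such that every $J_Z$-holomorphic curve through these points has action at least
\begin{equation}
\label{eqn:Z}
2dv-A-3M\ell\eta-\tfrac12\ \ge\ 2dv-3.
\end{equation}

For a large parameter $L$, we define an $\Omega$-compatible almost complex structure $J^L$ on the {\em block} $\{H_0\le s\le H_0+\Lambda\}$. Identify the {\em lower part} $\{H_0\le s\le H_1+\eps\eta\}$ of the block with $[-L,L]\times X$ by the map
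\[
(s,x)\longmapsto\big(H_{\mu(s)}(x)+h(s),\,x\big),
\]
where $h:[-L,L]\to[0,\eps\eta]$ is an increasing diffeomorphism with slope $1$ near the endpoints. The form $\Omega$ pulls back to $\Omega_\mu+h'\,ds\wedge d\tau$, which is compatible with $J_1$. We put $J^L=J_1$ on the lower part. On $Z$ we use $J_Z$, with a neck of length $L$ inserted in a thin collar of $\partial Z$. On the rest of the block we take a fixed compatible extension, admissible near the two graphs. By (P2) and (P6), we can arrange that over each $N_i$ the structure $J^L$ preserves both $V$ and the span of $\partial_s$ and $\partial_\tau$.

Now stack $N$ translates of the block, each with its $k$ points, and extend $J^L$ admissibly over the two ends. Proposition~\ref{prop:existence} gives a curve $u_L$ of degree $d$ through all $Nk$ points. We replace each multiply covered component by disjoint copies of the underlying somewhere injective curve, which does not change the degree or the energy. For large $d$ we have
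\[
d\Lambda\le\frac{3M}\eps+C,\qquad dv\le\frac C\eps,\qquad\frac{Ad}{d-g+1}\le1+C\eps.
\]
Therefore
\begin{equation}
\label{eqn:upper}
E(u_L)\le N\Big(\frac{3M}\eps+dv+C\Big)+O(1).
\end{equation}
Here and below, $O(1)$ denotes a quantity bounded independently of $N$ and $L$.

\begin{lemma}
\label{lem:genus}
The union $u_L^\circ$ of the components of $u_L$ that are not closed satisfies
\[
-\chi(u_L^\circ)\le C_\eps dN+O(1),
\]
where $C_\eps$ does not depend on $J_1$. For fixed $N$, the number and the genus of the closed components are bounded independently of $L$.
\end{lemma}

\begin{proof}
Over $N_i$, the form $a_i\omega_i$ is nonnegative on $J^L$-complex lines, and it is bounded above on them by the energy integrand. So by \eqref{eqn:upper},
\[
0\le\int_{u_L}\omega_i\le\frac{E(u_L)}\eps\le C_\eps N+O(1),
\]
and each component contributes a nonnegative amount to this integral. By \eqref{eqn:adjunction} and (P3), each component $u'$ satisfies
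\[
-\chi(u')\le Cd\sum_{i\ge1}\int_{u'}\omega_i+O(1).
\]
There are at most $d$ components that are not closed, and summing over them gives the first claim. The same inequality bounds the genus of a closed component. The number of closed components is bounded because the periods of $[\omega]$ form a discrete group.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $(*)$, and let $\eps>0$ be small. Put $B=2C_\eps/\eps$, where $C_\eps$ is the constant in Lemma~\ref{lem:genus}. This does not depend on $n$ or $d$. We can therefore choose a prime $n$ large enough for Theorem~\ref{thm:energy}, and then take the data from Proposition~\ref{prop:model} with $d$ large. Let $J_1$ be given by Theorem~\ref{thm:energy}, and form the curves $u_L$ of \S\ref{sec:stack}.

Fix a large $N$ and let $L\to\infty$. By \eqref{eqn:upper} and Lemma~\ref{lem:genus}, SFT compactness \cite{behwz} applies, and a subsequence of the $u_L$ converges to a building. In each copy of $Z$, the limit contains a $J_Z$-holomorphic curve through the $k$ points. By \eqref{eqn:Z}, for large $L$ the $\Omega$-area of $u_L$ in that copy, including its thin collar, is at least $2dv-4$.

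In the lower part of the $j$th block, the limit contains a $J_1$-holomorphic curve of degree $d$. Remove its closed components and call the result $u^j$. For large $L$, cut the domain of $u_L^\circ$ along its intersections with the necks bounding the lower parts. These intersections are circles of positive degree, so every resulting component has $\chi\le0$. Passing to the limit and removing closed components does not increase $-\chi$. Hence
\[
\sum_{j=1}^N-\chi(u^j)\le C_\eps dN+O(1).
\]
Each term is nonnegative, so for large $N$ at least $(1-\eps)N$ of the curves $u^j$ are $B$-bounded. By Theorem~\ref{thm:energy}, each of these has energy at least $M/\eps-1$. This energy is at most the lower limit of the $\Omega$-area of $u_L$ in the corresponding lower part.

The lower parts and the copies of $Z$ are disjoint. Adding their contributions, comparing with \eqref{eqn:upper}, dividing by $N$ and letting $N\to\infty$, we obtain
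\[
(2dv-4)+(1-\eps)\Big(\frac M\eps-1\Big)\le\frac{3M}\eps+dv+C.
\]
Thus $dv\le2M/\eps+C$. On the other hand, (P6) says that $dv\ge(2M+\delta)/\eps-C$. So $\delta\le C\eps$, which is false for small $\eps$.

We conclude that $(*)$ is impossible, and by Remark~\ref{rmk:sign} so is $(*)$ with the inequalities reversed. Taking $m$ to be an endpoint of $I(\lambda)$ proves (a). Under the hypothesis of (b), it also proves that $\rot(\nu)\in I(\lambda)$ for every ergodic $\nu$, and hence for every invariant probability measure by ergodic decomposition. Conversely, the set of all rotation rates is compact and convex, and it contains the rates of the Reeb orbits. It therefore contains $I(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dc}]
Every Reeb orbit has $\rho(\gamma)\ge1$, so $I(\lambda)\subset[0,\infty)$. Theorem~\ref{thm:main}(a) gives the first claim. Suppose that the second claim fails. Then there are trajectory segments of length tending to infinity whose mean rotation is at most a fixed negative number. The rotation is additive along trajectories up to a bounded error, so any weak limit of the uniform measures on these segments is an invariant measure with negative rotation rate. This contradicts Theorem~\ref{thm:main}(b).
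\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finsler}]
The geodesic flow is a Reeb flow on the unit tangent bundle. Trivialize $\xi$ by the vertical line field. Conjugate points occur exactly when the linearized flow takes the vertical line to the vertical line, and all such crossings are transverse and have the same sign. So the number of conjugate points along a segment of length $T$ differs from $2|\varrho_T|$ by a bounded amount. Now apply Theorem~\ref{thm:main}(a).
\end{proof}

\end{document}
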